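\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\he}{\hat\varepsilon}
\newcommand{\hv}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Generic singularities of Schubert varieties in finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
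Manivel and Cortez determined the singularity of a type $A$ Schubert variety at a general point of each component of its singular locus. We classify these generic singularities in every finite type. Apart from one surface singularity in type $G_2$, each is the cone over a smooth projective variety from an explicit list, which includes six varieties that occur only in type $F_4$. Every entry of the list occurs. When the group is simply-laced, the classification holds for the isolated singularities of arbitrary torus-stable subvarieties of a flag variety. The proof works with fixed loci of subtori and needs no computer calculation.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a simple complex algebraic group with Weyl group $W$, and let $X(w)$ be the Schubert variety of $w\in W$. Each irreducible component of the singular locus of $X(w)$ is a Schubert variety $X(x)$. Near a general point of this component, $X(w)$ is the product of an affine space and a variety with an isolated singularity, called a \emph{generic singularity} of $X(w)$. In type $A$ the components were found in \cite{BW03,Co03,KLR03,Ma01a}. Manivel \cite{Ma01b} and Cortez \cite{Co03} showed that in this type every generic singularity is the cone over $\PP^a\times\PP^b$ or over a quadric of even dimension. Brion and Polo \cite{BrP99} described the generic singularities in minuscule and cominuscule Grassmannians, and Kumar \cite{Ku96} found the singular loci in rank two. We refer to \cite{BL00} for the history of the problem. In this paper we classify the generic singularities in all finite types.

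The Schubert varieties with no singularities are well understood. They are detected by pattern avoidance \cite{Bi98,BP05}, and Richmond and Slofstra \cite{RS16} proved that they are iterated fibre bundles of Grassmannian Schubert varieties, which they listed. They point out that their global method does not reach the local form of Peterson's theorem, proved in \cite{CK03}, that smooth and rationally smooth points coincide in simply-laced type. Our classification is a local counterpart of theirs, and Grassmannians again supply most of the answer. The lines through a point of a generalized Grassmannian sweep out a Schubert variety which is a cone. In simply-laced type, these cones account for every generic singularity, and even for every isolated singularity of a subvariety stable under the maximal torus $T$. In the other types there are further examples. The local form of Peterson's theorem follows, together with a description of its failure in the remaining types.

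The proof is organized around a graph. Its vertices are the $T$-stable curves through the singular point, and its edges record the fixed loci of subtori of corank two. The fixed loci of corank three are Schubert singularities for groups of rank three, and can be listed by hand. Using this list, we show that one blow-up resolves the singularity, and that the exceptional divisor $Y$ has a $T$-stable line or conic for each edge. If there are no conics, a theorem of Hwang and Mok \cite{HM97} shows that $Y$ is Hermitian symmetric. If there is a conic, it restricts its neighbours so strongly that the whole graph is determined.

Several of these ideas have precedents. The study of Schubert singularities through $T$-stable curves and surfaces is due to Carrell, Peterson and Kuttler \cite{Ca94,CK03,CK06}, and our sets $\tau_\beta$ play the role of their Peterson translates. Fixed loci of subtori were used by Brion \cite{Br99} and Billey--Braden \cite{BB03}. Gaetz and Gao \cite{GG26} reduce the Lookup Conjecture to rank three in a similar spirit. The parallelogram condition in Section~\ref{S:lines} resembles the conditions on graphs studied in \cite{KMS04}.

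\section{Background and terminology}\label{S:back}

Fix $T\subset B\subset G$, with roots $\Phi$, positive roots $\Phi^+$ and opposite Borel subgroup $B^-$. A Schubert variety in $G/P$ pulls back to one in $G/B$ under a smooth map, so it suffices to consider $G/B$. For $x\le w$, the \emph{slice}
\[ N(x,w)=X(w)\cap B^-xB/B \]
is a normal affine variety of dimension $\ell(w)-\ell(x)$. Near $xB$, the variety $X(w)$ is the product of this slice and an affine space. The slices $N(x,w)$ and $N(x^{-1},w^{-1})$ are isomorphic, with weights differing by the action of $x$. The generic singularities are the slices that are singular exactly at the point $xB$. For such a slice, every left or right descent of $w$ is also one of $x$.

If $\Psi$ is a set of roots lying in an open half-space, let $\C^\Psi$ be the $T$-module with one coordinate $z_\rho$ of weight $\rho$ for each $\rho\in\Psi$. Every $T$-fixed point of $G/P$ has a neighbourhood of this form. The cell $B^-xB/B$ is isomorphic to $\C^{\Psi_x}$, where $\Psi_x=\Phi^+\cap x\Phi^+$, and $N(x,w)$ contains the $\rho$-axis if and only if $s_\rho x\le w$. Note that $\Psi_x$ contains every root that is a positive combination of its elements.

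From now on $N\subseteq\C^\Psi$ is an irreducible closed $T$-stable subvariety of dimension $d\ge2$ which is smooth away from $0$. Except when discussing type $G_2$, we assume that either
\begin{enumerate}[(i)]
\item $G$ is simply-laced, or
\item $G$ has type $B_n$, $C_n$ or $F_4$, $N=N(x,w)$, and $\Psi=\Psi_x$.
\end{enumerate}
Let $E$ be the set of roots whose axes lie in $N$. Every closed $T$-stable set of positive dimension contains an axis, so the projection $N\to\C^E$ is finite.

For a subspace $V$ spanned by roots, let $T_V$ be the largest subtorus on which these roots vanish. Its fixed locus is $N^V=N\cap\C^{\Psi\cap V}$, which is smooth away from $0$. A \emph{piece} of $N$ is an irreducible component of positive dimension of some $N^V$. Its \emph{rank} is the dimension of the span of its weights. Distinct components of $N^V$ meet only at $0$. If $N$ is a slice, then its pieces are slices for the root systems $\Phi\cap V$ \cite{BB03}.

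A piece $\Pi$ of rank two has one of two forms.
\begin{itemize}
\item It is smooth, and projects isomorphically onto the span of the axes it contains.
\item It projects isomorphically onto a quadric cone $z_\beta z_\gamma=cz_\mu^2$. Here $\beta$ and $\gamma$ are orthogonal long roots, $\mu=(\beta+\gamma)/2$, and these are the only roots of $\Psi$ in their plane.
\end{itemize}
In case (i) only the first form occurs, since $\Pi$ is a coordinate subspace or a surface $z_{\alpha+\alpha'}=cz_\alpha z_{\alpha'}$. In case (ii) this is \cite[Proposition 6.1]{Ku96}.

\begin{defn}
The graph $\Gamma$ of $N$ has vertex set $E$. Two vertices are adjacent if their axes lie in a common piece of rank two. The edge is a \emph{line} if this piece is smooth, and otherwise a \emph{conic} with \emph{midpoint} $\mu$. For $\beta\in E$, let $\tau_\beta$ consist of $\beta$, the vertices joined to $\beta$ by lines, and the midpoints of the conics at $\beta$. Let $\Theta$ be the set of all vertices and midpoints.
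\end{defn}

\begin{lemma}\label{L:graph}
\begin{enumerate}[(a)]
\item The functions $z_\eta$, $\eta\in\tau_\beta$, are \'etale coordinates on $N$ along the punctured $\beta$-axis. Hence $\Gamma$ is regular of degree $d-1$.
\item The graph $\Gamma$ is connected. The pieces that are components of $N^V$ correspond to the connected components of the subgraph induced on $E\cap V$.
\item In case (ii), suppose a vertex $\rho$ is a positive combination of two other roots of $\Psi$. Then both extreme roots of $\Psi$ in their plane are vertices, and lie in one piece of rank two with $\rho$. In particular, no midpoint is a vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
The normal space to the $\beta$-axis in $N$ is the direct sum of its $T_P$-fixed subspaces, where $P$ runs over the planes containing $\beta$. These subspaces are the normal spaces of the axis in the pieces of rank two, and (a) follows.

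The quotient of $N\setminus0$ by a contracting one-parameter subgroup is an irreducible projective $T$-variety with fixed point set $E$. Its fixed points are connected by $T$-stable curves. Each such curve comes from a $T$-stable surface in $N$, which lies in a piece of rank two. Thus $\Gamma$ is connected, and applying this to each piece gives (b).

For (c), in the relevant dihedral coset the element $s_\rho x$ lies above both elements covering $x$.
\end{proof}

\section{Main results}

Products of projective varieties are always Segre embedded, and $Q^m$ is the smooth quadric of dimension $m$. We write $S(2^p,1^q)$ for the rational normal scroll of the bundle $\OO(2)^p\oplus\OO(1)^q$ on $\PP^1$, and $R(a,q)$ for the scroll of $\OO(2)\oplus\OO(1)^q$ on $\PP^a$. Thus $R(a,0)$ is the Veronese variety. Let $\QQ\subset S(2^3,1^3)$ be the quadric bundle $x_1y_1+x_2y_2+x_3y_3=0$, where $x_i$ and $y_i$ are the fibre coordinates on the two kinds of summands. We write $\mathbb S_{10}$ for the spinor tenfold, and $Z\cap H$ for a smooth hyperplane section of $Z$.

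The \emph{variety of lines} of a minimally embedded generalized Grassmannian is the variety of lines through a point, viewed in the projectivized tangent space. In simply-laced type it is obtained by deleting the marked node from the Dynkin diagram and marking its neighbours, so it is a product of at most three minuscule varieties \cite{LM03}.

\begin{thm}\label{T:main}
Let $N$ be a generic singularity of a Schubert variety of finite type. If $G$ is not of type $G_2$, then $N$ is isomorphic to the affine cone over one of the following varieties $Y$:
\begin{enumerate}
\item a non-linear variety of lines of a simply-laced generalized Grassmannian;
\item $\PP^a\times Q^{2m+1}$, with $a,m\ge0$;
\item $R(a,q)$, with $a\ge1$ and $q\ge0$;
\item $S(2^p,1^q)$, with $p\ge2$ and $q\ge1$;
\item one of the six varieties in the following table.
\end{enumerate}
\begin{center}
\begin{tabular}{l|c|c|l}
$Y$ & $\dim N$ & multiplicity & $P_{x,w}(t)$\\ \hline
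$\PP^1\times R(2,0)$ & $4$ & $12$ & $1+t$\\
$\PP^1\times S(2,1)$ & $4$ & $9$ & $1+2t$\\
$\Gr(2,5)\cap H$ & $6$ & $5$ & $1+t^2$\\
$\QQ$ & $6$ & $15$ & $1+t+t^2$\\
$\LG(3,6)$ & $7$ & $16$ & $1+t^3$\\
$\mathbb S_{10}\cap H$ & $10$ & $12$ & $1+t^3$
\end{tabular}
\end{center}
Only (1) occurs when $G$ is simply-laced, and (5) occurs only in type $F_4$. In type $G_2$, the generic singularities are the cones over a conic, a twisted cubic and $Q^3$, and the surface $z_1z_2=z_3^3$.

Conversely, each of these singularities is a generic singularity of some Schubert variety.
\end{thm}

For any such cone, the multiplicity is $\deg Y$, and the Kazhdan--Lusztig polynomial is $\sum_{2i\le\dim Y}(b_{2i}(Y)-b_{2i-2}(Y))t^i$. This gives the last two columns of the table.

\begin{example}
In type $B_4$, take the signed permutations $x=421\bar3$ and $w=\bar342\bar1$. The vertices of $N(x,w)$ are $\eps_1\pm\eps_3$, $\eps_2\pm\eps_3$, $\eps_3+\eps_4$ and $\eps_4$. Its graph is a triangular prism with two conics, and $N(x,w)$ is the cone over $S(2,2,1)$. This is verified in Section~\ref{S:exist}.
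\end{example}

For simply-laced groups, the Borel subgroup plays no role.

\begin{thm}\label{T:tvar}
Let $G$ be simply-laced, and let $Z\subseteq G/P$ be an irreducible $T$-stable closed subvariety. If $z$ is an isolated singular point of $Z$, then a neighbourhood of $z$ is isomorphic to the cone over a variety in Theorem~\ref{T:main}(1). In particular, $Z$ is normal at $z$.
\end{thm}

Theorem~\ref{T:tvar} applies, for instance, to torus orbit closures and to closures of cells in regular semisimple Hessenberg varieties. The next statement contains the local form of Peterson's theorem.

\begin{cor}
Every generic singularity of a Schubert variety is resolved by blowing up its singular point. It is rationally smooth if and only if it is the cone over $R(a,0)$ or $Q^{2m+1}$, or occurs in type $G_2$. In particular, if $G$ is simply-laced then the smooth and rationally smooth loci of every Schubert variety coincide.
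\end{cor}
\begin{proof}
One blow-up resolves a cone over a smooth variety, and it also resolves $z_1z_2=z_3^3$, which is a quotient singularity. The cone over $Y$ is rationally smooth exactly when $Y$ has the Betti numbers of a projective space, so the second claim follows by inspection. The rationally smooth locus is open. If it contains a singular point, it therefore contains the general point of a component of the singular locus.
\end{proof}

\section{Slices of rank three}\label{S:three}

We use the usual coordinates $\eps_i$ in types $B_3$ and $C_3$, with $\he_i=\eps_i$ in type $B$ and $\he_i=2\eps_i$ in type $C$. Elements of $W$ are written as signed permutations, and the last simple reflection changes the sign of $\eps_3$.

\begin{prop}\label{P:three}
In case (ii), every singular piece of rank three is $T$-equivariantly isomorphic to the cone over a smooth projective variety. In type $A_3$ this variety is $\PP^1\times\PP^1$. Otherwise the piece has type $B_3$ or $C_3$, and up to the action of the Weyl group it appears in the following table.
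\begin{center}\small
\begin{tabular}{r|c|c|l|c|c}
 & $x$ & $w$ & vertices & type $B$ & type $C$\\ \hline
1 & $132$ & $3\bar21$ & $\eps_1-\eps_2,\ \eps_1-\eps_3,\ \he_2,\ \he_3$ & $Q^2$ & $S(2,1)$\\
2 & $13\bar2$ & $3\bar2\bar1$ & $\eps_1-\eps_2,\ \eps_1-\eps_3,\ \eps_2+\eps_3,\ \he_3$ & -- & $Q^2$\\
3 & $21\bar3$ & $\bar123$, $\bar32\bar1$ & $\eps_1+\eps_3,\ \eps_1-\eps_3,\ \eps_2-\eps_3,\ \eps_2+\eps_3$ & $Q^2$ or $S(2,2)$ & $Q^2$\\
4 & $31\bar2$ & $\bar23\bar1$ & $\eps_1+\eps_2,\ \eps_1-\eps_2,\ \he_3,\ \eps_2+\eps_3$ & $S(2,1)$ & --\\
5 & $1\bar2\bar3$ & $\bar2\bar13$ & $\eps_1+\eps_2,\ \eps_1+\eps_3,\ \eps_1-\eps_2,\ \eps_1-\eps_3$ & $Q^2$ & $Q^2$\\
6 & $3\bar21$ & $\bar2\bar13$ & $\eps_1-\eps_2,\ \he_1,\ \eps_2+\eps_3,\ \he_3$ & $Q^2$ & --\\
7 & $\bar321$ & $\bar1\bar32$ & $\eps_1-\eps_3,\ \eps_2-\eps_3,\ \he_2,\ \he_1$ & $Q^2$ & $S(2,1)$\\
8 & $\bar32\bar1$ & $\bar1\bar3\bar2$ & $\eps_1-\eps_3,\ \eps_2-\eps_3,\ \he_2,\ \eps_1+\eps_2$ & -- & $Q^2$\\
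9 & $21\bar3$ & $\bar12\bar3$ & $\eps_i\pm\eps_3,\ \he_i$ \ $(i=1,2)$ & $\PP^1\times\PP^2$ & $S(2,1,1)$\\
10 & $321$ & $\bar1\bar23$ & $\he_i,\ \eps_i+\eps_j$ \ $(i\ne j)$ & $Q^4$ & --\\
11 & $12\bar3$ & $\bar3\bar2\bar1$ & $\eps_1-\eps_2,\ \he_2,\ \eps_1\pm\eps_3,\ \eps_2\pm\eps_3$ & -- & $Q^4$\\
12 & & & $\eps_1\pm\eps_2,\ \eps_1\pm\eps_3$ & $Q^3$ & --\\
13 & & & $\he_1,\ \he_2,\ \he_3$ & -- & $R(2,0)$
\end{tabular}
\end{center}
In rows 1--8 the graph is a $4$-cycle in the order listed. In row 9 it is a prism, whose triangles are given by $i=1$ and $i=2$. In rows 10 and 11 it is an octahedron, whose opposite pairs of vertices all have the same sum. In rows 12 and 13 it is complete.
\end{prop}
\begin{proof}
We may assume that $N$ itself is the piece. A product of two slices of positive dimension cannot have an isolated singularity, so $\Phi$ is irreducible.

Suppose first that $\Gamma$ is complete. Then $|E|=d$, so the finite map $N\to\C^E$ is surjective. The preimage of a nonzero point of the $\beta$-axis is a single smooth point. By the localization formula, the local degree there is the product of the weights in $E\setminus\beta$ divided by the product of those in $\tau_\beta\setminus\beta$, taken modulo $\beta$. This equals $2^c$, where $c$ is the number of conics at $\beta$. Hence $c$ is independent of $\beta$. If $c=0$ then $N$ is smooth, so $c>0$ and all vertices are long.

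In type $C_3$ there are then three vertices, and $c=2$. The variety $N$ is toric, and its lattice is generated by $\tau_\beta$. This gives row 13. In type $B_3$ we have $c=1$, so $N$ is a normal double cover $z^2=f$ of $\C^E$. All conics have the weight of $z$ as their midpoint, which gives row 12.

Now suppose that $\Gamma$ is not complete. Then $d\ge3$ and $|E|>d$, so $X(w)$ is not rationally smooth \cite{Ca94}. In type $A_3$ this leaves $3412$ and $4231$, whose generic singularities are cones over $Q^2$. In types $B_3$ and $C_3$ there are fourteen elements which are not rationally smooth \cite{Bi98}. They are the eleven elements $w$ in the table and the inverses of those in rows 2, 4 and 7.

For each of the eleven, list the $x$ which have all the left and right descents of $w$ and satisfy $\ell(w)-\ell(x)\ge3$. With two exceptions, each $x$ in this list either appears in the table, or lies strictly below one that appears for the same $w$ and so is not maximal. The exceptions are $21\bar3$ and $1\bar3\bar2$ for $w=\bar3\bar2\bar1$, and these have $|E|=d$. The vertices are found from the condition $x<s_\rho x\le w$.

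In rows 1--8 we have $d=3$, so $N$ is a normal toric variety. Each $\tau_\beta$ is a basis of its lattice, so $|\det\tau_\beta|$ is independent of $\beta$. Let $\rho_1,\dots,\rho_4$ be the vertices in cyclic order. The coefficients in the linear relation among them are proportional to the determinants of the complementary triples. No vertex in these rows can lie on two conics. So, up to relabelling, there are two possibilities. Either $\rho_1+\rho_3=\rho_2+\rho_4$ and there are no conics or two opposite conics, or $\rho_1+2\rho_3=\rho_2+2\rho_4$ and $\rho_1\rho_2$ is the only conic. These give $Q^2$, $S(2,2)$ and $S(2,1)$ respectively. Computing the relation in each row gives the entries of the table.

For the remaining rows, let $E_\bullet$ be the standard isotropic flag and put $U=E_2^\perp/E_2$. In row 9, $X(w)$ is pulled back from the variety of isotropic planes meeting $E_2$, and the slice is taken at $E_2$. It consists of the tensors $\varphi\otimes v\in E_2^*\otimes U$ in type $B$, and of the pairs $(\varphi\otimes v,t\varphi^2)$ in type $C$.

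In row 10, $X(w)$ is pulled back from the divisor of maximal isotropic subspaces meeting $E_3$. In type $B$ this is a tangent hyperplane section of $Q^6$. In type $C$ the slice is the symmetric $3\times3$ determinantal hypersurface, whose singularity is not isolated.

In row 11, $X(w)$ is defined by $F_1\subset E_2^\perp$ and $F_2\subset E_1^\perp$. In type $C$, use a symplectic basis $e_i,f_i$. Let $F_2$ be spanned by the vectors $e_i+v_i+\sum_j m_{ji}f_j$, where $i,j\le2$ and $v_i\in U$. Let $F_1$ be spanned by the first of these plus $t$ times the second. The equations are $m_{11}=m_{12}=m_{21}+tm_{22}=0$, and isotropy of $F_2$ becomes $\omega(v_1,v_2)=\pm tm_{22}$. This is the cone over $Q^4$. In type $B$, the quadric cone $N(21\bar3,2\bar3\bar1)$ is a component of a fixed locus in $N(21\bar3,w)$. So $21\bar3$ is a singular point, and $x$ is not maximal.
\end{proof}

Let $\beta=\mu+\delta$ and $\gamma=\mu-\delta$ be the ends of a conic. A \emph{$B$-space} is a subspace containing this conic whose roots form a system of type $B_3$, with short roots $\pm\mu,\pm\delta,\pm\nu$. A \emph{$C$-space} is one of type $C_3$, with long roots $\pm\beta,\pm\gamma,\pm\lambda$. The following statements are read off from Proposition~\ref{P:three}. For (c), note that a piece containing a conic is singular.

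\begin{cor}\label{C:rules}
In case (ii), the graph has the following properties.
\begin{enumerate}[(a)]
\item Let $\eta$ and $\eta'$ be non-adjacent vertices joined by lines to a vertex $\beta$. Then $\sigma=\eta+\eta'-\beta$ is a root in $\Psi$ other than $\beta$. Either $\sigma$ is a vertex, joined by lines to $\eta$ and $\eta'$ and not adjacent to $\beta$, or it is the midpoint of a conic with $\eta$ or $\eta'$ as an end.
\item Let $\{\eta,\eta-\delta\}$ and $\{\eta',\eta'-\delta\}$ be disjoint edges of one piece of rank three, where $\delta$, $\eta$ and $\eta-\delta$ are short roots. Then $\eta$ is adjacent to $\eta'$, and $\eta-\delta$ to $\eta'-\delta$.
\item If $\beta\gamma$ is a conic, then every neighbour $\eta\ne\gamma$ of $\beta$ lies in a $B$-space or a $C$-space and has one of four types.
\begin{enumerate}
\item[(V)] $\eta=\lambda$, and $\beta,\gamma,\eta$ form a triangle of conics.
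\item[(Q)] $\eta=\mu+\nu$. The vertices $\mu\pm\nu$ form a conic, and both are joined by lines to $\beta$ and $\gamma$.
\item[(A)] $\eta=\nu+\delta$, and $\eta$ is joined by a conic to its \emph{partner} $\eta-2\delta$.
\item[(L)] $\eta$ is one of $\nu+\delta$, $\nu$, $(\lambda+\beta)/2$ and $(\lambda-\gamma)/2$, and is joined by a line to its \emph{partner} $\eta-\delta$.
\end{enumerate}
In types A and L, the edges from $\beta$ to $\eta$ and from $\gamma$ to the partner are lines. Each $B$-space or $C$-space contains at most one such $\eta$, except for a pair $\mu\pm\nu$ of type Q or a pair $(\beta\pm\lambda)/2$ of type L.
\end{enumerate}
\end{cor}

\section{Blowing up the singular point}\label{S:blow}

Let $\tilde N$ be the blow-up of $N$ at $0$, and let $Y\subset\PP(\C^\Psi)$ be the exceptional divisor. Write $p_\rho$ for the coordinate points. Since type $G_2$ is excluded, all roots $\eta,\rho$ satisfy
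\begin{equation}\label{E:pair}
(\eta,\rho^\vee)\le2,\qquad\text{and}\qquad(\eta,\rho^\vee)\le1\ \text{ if }\eta\ne\rho\text{ and }|\eta|\le|\rho|.
\end{equation}

\begin{prop}\label{P:blow}
The varieties $\tilde N$ and $Y$ are smooth and irreducible. The $T$-fixed points of $Y$ are the $p_\beta$ with $\beta\in E$, and the embedded tangent space at $p_\beta$ is spanned by the $p_\eta$ with $\eta\in\tau_\beta$. Every $T$-stable curve in $Y$ lies in the linear space or conic coming from a piece of rank two.
\end{prop}
\begin{proof}
If $\rho\notin E$, then some equation of $N$ of weight $k\rho$ contains the monomial $z_\rho^k$. By \eqref{E:pair}, no monomial of this weight has degree less than $k$. Hence $p_\rho\notin Y$.

Fix $\beta\in E$ and put $u_\rho=z_\rho/z_\beta$. By Lemma~\ref{L:graph}(a), each $u_\rho$ has an expansion $f_\rho$ along the punctured $\beta$-axis. This is a power series in the $u_\eta$, $\eta\in\tau_\beta\setminus\beta$, with coefficients in $\C[z_\beta^{\pm1}]$. Call $\beta$ \emph{good} if no negative power of $z_\beta$ occurs in any $f_\rho$. Every vertex of a piece of rank two is good for that piece. In case (ii), Proposition~\ref{P:three} shows that the same holds in rank three.

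\emph{Step 1: If $\beta$ is good, then $\tilde N$ and $Y$ are smooth at $p_\beta$.} Let $I$ be the ideal of $\tilde N$ in $\C[z_\beta,u]$, where $u=(u_\rho)_{\rho\ne\beta}$. For $\rho\notin\tau_\beta$, the element $u_\rho-f_\rho$ lies in the ideal generated by $I$ in $\C[z_\beta^{\pm1}][[u]]$. We can express it using $T$-eigenvectors. Every $u_\rho$ has nonpositive weight under $\beta^\vee$, so an eigenvector in this ring has a pole of finite order along $z_\beta=0$. Thus $z_\beta^k(u_\rho-f_\rho)\in I\,\C[[z_\beta,u]]$ for some $k$. By flatness, $z_\beta$ is not a zero divisor modulo this ideal, so we can take $k=0$.

Comparing dimensions, the completion of $\tilde N$ at $p_\beta$ is the graph of the $f_\rho$. So $z_\beta$ and the $u_\eta$ are local coordinates, and $Y$ is defined by $z_\beta=0$. The $f_\rho$ have no terms linear in the $u_\eta$ alone, because the weights are distinct. This gives the stated tangent space.

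\emph{Step 2: Vertices of maximal length are good.} Suppose $\beta$ has maximal length in $E$, and $z_\beta^{-k}u_{\eta_1}\cdots u_{\eta_m}$ occurs in $f_\rho$ with $k\ge1$. Pairing its weight with $\beta^\vee$ gives $(\rho,\beta^\vee)\le2-2k-m\le-m$. Thus $m\le2$, and $m\le1$ in case (i). The same monomial then occurs in the expansion for the piece through the $\beta$-axis in the span of $\beta,\eta_1,\dots,\eta_m$. This piece has rank at most $m+1$, a contradiction.

\emph{Step 3: In case (ii), if $\beta$ is joined by a line to a good vertex $\gamma$, then $\beta$ is good.} Let $\Pi$ be the piece of rank two containing this edge, let $P$ be its plane, and let $y$ be a general point of the line $p_\beta p_\gamma$. By Step 1, $\tilde N$ is smooth at $y$. The normal space of $\tilde\Pi$ in $\tilde N$ at $y$ decomposes under $T_P$ into its normal spaces in the blow-ups of the pieces of rank three containing $\Pi$. On each of these blow-ups, the relevant functions among $z_\beta,u_\eta$ are coordinates at $p_\beta$, and hence at $y$. It follows that $z_\beta$ and the $u_\eta$, $\eta\in\tau_\beta\setminus\beta$, are coordinates on $\tilde N$ at $y$.

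Now expand $u_\rho$ along $\tilde\Pi$ in the variables $u_\eta$ with $\eta\in\tau_\beta\setminus P$. Each coefficient is a rational $T$-eigenfunction on $\tilde\Pi$, regular at $y$ and on the punctured $\beta$-axis. A component of its polar divisor in our chart is $T$-stable and does not contain the axis, so its equation contains a monomial $z_\beta^k$. By \eqref{E:pair}, the whole equation is divisible by $z_\beta^k$. The divisor $z_\beta=0$ is not polar, since it contains $y$. Therefore every coefficient is regular at $p_\beta$, and $\beta$ is good.

Since $\Gamma$ is connected and the ends of conics are long, all vertices are good. So $\tilde N$ and $Y$ are smooth at their fixed points, and hence everywhere. Each edge gives a line or conic in $Y$, so $Y$ is connected. Finally, a $T$-stable curve through $p_\beta$ is fixed by $T_P$ for some plane $P$ containing $\beta$. The component of the smooth variety $\tilde N^{T_P}$ through $p_\beta$ is the blow-up of a piece of rank two.
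\end{proof}

\begin{prop}\label{P:rigid}
Suppose that $Y$, embedded in its linear span, is a projective space or one of the varieties in Theorem~\ref{T:main}(1)--(5). Then $N$ is isomorphic to the affine cone over $Y$.
\end{prop}
\begin{proof}
Each such $Y$ is projectively normal, with $H^1(\OO_Y(k))=0$ for $k\ge1$. We claim that also $H^1(T_Y(k))=0$ for $k\ge1$. For homogeneous $Y$ this follows from Griffiths' vanishing theorem, since $T_Y$ is globally generated.

The scrolls, $\QQ$ and $\PP^1\times S(2,1)$ are bundles over some $\PP^a$ whose fibre $F$ is a projective space or a quadric. They are associated with $\OO(1)$ and an action of $\C^*$ that has weights $1$ and $2$ on $U=H^0(\OO_F(1))$. The space $H^0(T_F(k))$ is a subquotient of $U^*\otimes S^{k+1}U$, so its weights are nonnegative. Thus the twisted relative tangent bundle pushes forward to a sum of line bundles of nonnegative degree. The twisted pullback of $T_{\PP^a}$ pushes forward to a sum of positive twists of $T_{\PP^a}$. There are no higher direct images, and the claim follows.

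Finally, let $Y=Z\cap H$ with $Z=\Gr(2,5)$ or $\mathbb S_{10}$. Then $H^1(T_Z(k)|_Y)=0$ by Bott's theorem. The hyperplane has an open orbit under $\Aut Z$, so $H^0(T_Z)\to H^0(\OO_Y(1))$ is surjective. Hence so is $H^0(T_Z(k)|_Y)\to H^0(\OO_Y(k+1))$, and the normal bundle sequence gives the claim.

Now filter $H^0(\OO_{\tilde N})$ by order of vanishing along $Y$. The associated graded ring embeds in $A=\bigoplus_kH^0(\OO_Y(k))$, which is generated by the $z_\rho$. So it equals $A$, and $H^0(\OO_{\tilde N})=\C[N]$. Thus the equations of $N$ are those of the cone, perturbed by terms of higher degree. By \cite{Sc73}, the degree $k$ part of $T^1_A$ embeds in $H^1$ of an extension of $T_Y(k)$ by $\OO_Y(k)$, so it vanishes for $k\ge1$. We can therefore remove the perturbation one degree at a time by $T$-equivariant changes of coordinates. The process terminates, because only finitely many monomials have any given weight.
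\end{proof}

\section{Graphs without conics}\label{S:lines}

We first prove a statement that does not involve root systems. Let $U$ be a $T$-module with one-dimensional weight spaces, and let $Y\subseteq\PP(U)$ be a smooth irreducible $T$-stable closed subvariety. Call a weight $\beta$ a vertex if $p_\beta\in Y$, and call two vertices adjacent if the line through them lies in $Y$. Consider the following conditions.
\begin{enumerate}
\item[(L1)] The embedded tangent space at each $p_\beta$ is spanned by $p_\beta$ and its neighbours.
\item[(L2)] If $\gamma$ and $\eta$ are distinct non-adjacent neighbours of $\beta$, then $\gamma+\eta-\beta$ is a vertex adjacent to $\gamma$ and $\eta$, and is neither equal nor adjacent to $\beta$.
\end{enumerate}
Assume (L1), and let $\ell$ be the line of an edge $\beta\gamma$. The twisted normal bundle $\mathcal N_{\ell/Y}(-1)$ is a subbundle of a trivial bundle, so it splits equivariantly into line bundles $\OO(-k)$ with $k\ge0$. This gives a bijection from the other neighbours of $\beta$ to the other neighbours of $\gamma$, of the form
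\begin{equation}\label{E:match}
\phi(\eta)=\eta+k_\eta(\gamma-\beta),\qquad k_\eta\ge0.
\end{equation}

\begin{lemma}\label{L:square}
If $\Gamma$ has no conics, then the exceptional divisor $Y$ satisfies (L1) and (L2).
\end{lemma}
\begin{proof}
Condition (L1) is part of Proposition~\ref{P:blow}. In case (ii), condition (L2) is Corollary~\ref{C:rules}(a). In case (i), give the roots squared length $2$. The squared distance between two roots of $\Psi$ is $2$, $4$ or $6$, so $k_\eta\le1$. If $\eta$ is not adjacent to $\gamma$, then $\sigma=\phi(\eta)=\eta+\gamma-\beta$ is adjacent to $\gamma$ and differs from $\beta$. By symmetry it is also adjacent to $\eta$. If $\sigma$ were adjacent to $\beta$, then injectivity of $\phi$ would give $\phi(\sigma)=\eta+2(\gamma-\beta)$. This is too far from $\eta$.
\end{proof}

We will use two theorems. The first is due to Hwang and Mok \cite{HM97}. Suppose the structure group of the tangent bundle of a uniruled projective manifold reduces to a connected reductive proper subgroup of $\mathrm{GL}_n$ acting irreducibly. Then the manifold is an irreducible Hermitian symmetric space. The second is due to H\"oring \cite[Theorem 1.4]{Ho07}. If the tangent bundle of a rationally connected projective manifold is a sum of two subbundles, one of them integrable, then the splitting comes from a product decomposition.

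\begin{prop}\label{P:minuscule}
If $Y$ satisfies (L1) and (L2), then $Y$ is a Segre product of minimally embedded minuscule varieties.
\end{prop}
\begin{proof}
We use induction on $\dim Y$. By (L2), there is a bijection of the form \eqref{E:match} with $k_\eta=0$ for the common neighbours of $\beta$ and $\gamma$, and $k_\eta=1$ for the others. It is the only bijection of that form, as one sees by descending induction along each string of weights in the direction $\gamma-\beta$. So the normal bundle of $\ell$ has a summand $\OO(1)$ for each common neighbour, and its other summands are trivial. Thus every $T$-stable line is free. The non-free lines form a closed $T$-stable set, so all lines in $Y$ are free.

Let $Z\subset\PP(T_{p_\beta}Y)$ be the scheme of lines through $p_\beta$. It is smooth, and its vertices are the neighbours of $\beta$. Its tangent space at $\gamma$ is $H^0(\mathcal N_{\ell/Y}(-1))$, which is spanned by the common neighbours of $\beta$ and $\gamma$. We claim that the components of $Z$ satisfy (L1) and (L2), with the same adjacency as in $Y$.

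Let $\mathrm{II}$ be the second fundamental form of $Y$ at $p_\beta$. The map $\mathrm{II}(\gamma,\cdot)$ is the derivative of the tangent space along $\ell$. Hence $\mathrm{II}(\gamma,\eta)\ne0$ exactly when $\eta$ is neither equal nor adjacent to $\gamma$, and for fixed $\gamma$ these values have distinct weights. The base scheme of $\mathrm{II}$ contains $Z$ and has the same tangent space at $\gamma$, so it agrees with $Z$ near $\gamma$. It contains the line from $\gamma$ to each common neighbour. This proves (L1) for $Z$.

For (L2), let $\gamma$ and $\eta$ be non-adjacent neighbours of $\theta$ in $Z$. We must show that $\theta'=\gamma+\eta-\theta$ is adjacent to $\beta$. The component of $\mathrm{II}$ of weight $\gamma+\eta-\beta$ is a quadric that vanishes on $Z$ and contains the monomial $z_\gamma z_\eta$. In its second order expansion along $Z$ at $\theta$, this monomial can be cancelled only by a term $z_\theta z_{\theta'}$. So $\theta'$ is a vertex of $Z$, and the claim is proved.

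By induction, the components $Z_i$ of $Z$ are homogeneous and linearly normal. They are spanned by their vertices, so $T_{p_\beta}Y$ is the direct sum of their spans. The family of all pointed lines is smooth and projective over $Y$. The variety $Y$ is rational by the Bia\l ynicki-Birula decomposition, and hence simply connected. So each component of this family has connected fibres.

Rational homogeneous varieties are locally rigid. Hence the configuration $(Z_i)$ is constant, up to projective equivalence, on a $T$-stable neighbourhood of each fixed point. These neighbourhoods cover $Y$, so it is constant on all of $Y$. We obtain a splitting $T_Y=\bigoplus\VV_i$, where $\VV_i$ is spanned by the lines of the $i$th family.

Suppose there is only one family. If $Z$ is linear, then so is $Y$. Otherwise the structure group of $T_Y$ reduces to the connected linear automorphism group of the cone over $Z$. By the theorem of Hwang and Mok, $Y$ is an irreducible Hermitian symmetric space. Since $Y$ contains a line, $\OO(1)$ generates its Picard group.

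Suppose there are several families, and let $\VV'=\bigoplus_{i\ne1}\VV_i$. On a line of the first family, the positive part of $T_Y$ lies in $\VV_1$, so $\VV'$ is trivial. Let $F$ be a general fibre of the quotient of $Y$ by chains of these lines. It is smooth and rationally connected, and its rational $1$-cycles are generated by these lines \cite[IV.3.13.3, IV.4.16]{Ko96}. Its tangent bundle contains $\VV_1|_F$, so it splits as $\VV_1|_F\oplus\mathcal W$. The normal bundle of $F$ is trivial, so $\mathcal W$ has degree zero on the lines, and hence on a very free curve. This forces $\mathcal W=0$, so $\VV_1$ is integrable. By H\"oring's theorem, $Y$ is a product. The factors through a fixed point satisfy (L1) and (L2), so we can apply induction to them.

In either case $Y$ is a product of Hermitian symmetric spaces, and $\OO(1)$ is minimal on each factor. Choose a maximal torus of $\Aut Y$ containing the image of $T$. It preserves each of the finitely many $T$-stable lines, and by (L1) these account for all of its stable curves. Thus the factors are minuscule. Then $h^0(\OO_Y(1))$ equals the number of vertices, so $Y$ is linearly normal in its span.
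\end{proof}

\begin{prop}\label{P:lines}
If $\Gamma$ has no conics, then $Y$ is linear or belongs to family (1) of Theorem~\ref{T:main}.
\end{prop}
\begin{proof}
By Lemma~\ref{L:square} and Proposition~\ref{P:minuscule}, $Y$ is a product of minuscule varieties, and $E$ is an affine image of its set of weights. Let $r$ be its rank as a Hermitian symmetric space. Taking strongly orthogonal roots, we see that each edge lies in an induced $r$-cube of $\Gamma$ whose vertices are an affine image of a cube.

If $r=1$, then $Y$ is linear. If $r=2$, then $Y$ is $\PP^a\times\PP^b$, $Q^{2m}$, $\Gr(2,n)$, $\mathbb S_{10}$ or the Cayley plane. These are varieties of lines in types $A$, $D$, $D$, $E_6$ and $E_7$ respectively. So assume $r\ge3$.

Suppose first that all vertices have the same length, normalized so that its square is $2$. The cubes are inscribed in a sphere, so they are rectangular. Squared distances in $E$ are $2$, $4$ or $6$. Hence $r=3$, and every edge has squared length $2$. The edge vectors therefore form an isometric copy of the root system of $\Aut Y$. For such a root $\alpha$, the function $\eta\mapsto(\eta,\alpha)$ on $E$ agrees with the usual pairing of minuscule weights with $\alpha$. Indeed, the two functions have the same linear part and agree on an edge parallel to $\alpha$.

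Thus the lowest weight $\beta$ and the simple roots of $\Aut Y$ have a connected Cartan matrix as their Gram matrix. If these vectors were dependent, then the barycentre of $E$ would lie in the span of the roots of $\Aut Y$ and be orthogonal to it. It would then be $0$, which is impossible in a half-space. So we have a simply-laced Dynkin diagram with a marked node $\beta$, and $Y$ is its variety of lines.

Next let $G$ have type $B_n$ or $C_n$. By Proposition~\ref{P:three}, no piece of rank at most three contains an induced $3$-cube. So at least four coordinate functions are nonzero on each $3$-cube. A nonzero affine function is nonzero on at least four of the eight vertices, and a root has at most two nonzero coordinates. Therefore every vertex has the form $\pm\eps_i\pm\eps_j$ with $i\ne j$, and the previous case applies.

Finally, let $G$ have type $F_4$. A $4$-cube would give eight pairs of roots in a half-space with the same sum. But there are at most seven such pairs if the sum is a root, and at most four otherwise. So $r=3$. Since $|E|\le24$, the variety $Y$ is one of $\PP^a\times Q^{2m}$, $\PP^1\times\PP^2\times\PP^2$, $\PP^1\times\PP^2\times\PP^3$, $\PP^1\times\Gr(2,5)$ and $\Gr(3,6)$. These are varieties of lines in types $D$, $E_6$ and $E_7$.
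\end{proof}

Propositions~\ref{P:lines} and \ref{P:rigid} prove Theorem~\ref{T:tvar}. Indeed, an isolated singular point is $T$-fixed. The intersection of $Z$ with the chart $\C^\Psi$ at this point is smooth away from $0$, because $T$ contracts the chart. Its dimension is at least two, since the $T$-stable curves are coordinate axes.

\section{Graphs with a conic}\label{S:conics}

In this section we are in case (ii), and $\Gamma$ contains a conic with ends $\beta=\mu+\delta$ and $\gamma=\mu-\delta$. We refer to the three parts of Corollary~\ref{C:rules} as rules (a), (b) and (c).

\begin{lemma}\label{L:LL}
Let $\eta$ and $\eta'$ be distinct neighbours of $\beta$ of types A or L. Then they are joined by a line, unless one has type A and the other lies in a $C$-space.
\end{lemma}
\begin{proof}
If both are long then they are not orthogonal, so an edge between them is always a line. Suppose they are not adjacent, so that $\sigma=\eta+\eta'-\beta$ is a root. If both lie in $B$-spaces, then $\sigma=\nu+\nu'-\mu+k\delta$ with $|k|\le1$, which is not a root. So we may assume that both have type L and that $\eta$ lies in a $C$-space. Then $\eta$ and $\eta-\delta$ are short.

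By rule (b), there is no edge between $\{\eta,\eta-\delta\}$ and $\{\eta',\eta'-\delta\}$. So rule (a) also applies to the two partners at $\gamma$, and it gives the same root $\sigma$. One of $\eta'$ and $\eta'-\delta$ is short, and the ends of a conic are long, so $\sigma$ is a vertex. It is joined by lines to $\eta$ and $\eta'-\delta$.

Now apply rule (a) at $\sigma$. The root $\eta+(\eta'-\delta)-\sigma=\mu$ is not a vertex, so it is the midpoint of a conic ending at $\eta$ or $\eta'-\delta$. But $\eta$ is short, and $\eta'-\delta$ is either short or orthogonal to $\mu$. This is a contradiction.
\end{proof}

\subsection{Determination of the graph}

We say that $Y$ \emph{matches} a smooth projective variety $Y_0$ if $T$ acts linearly on $Y_0$ with the same fixed point weights $E$ and the same tangent weights $\tau_\beta$. Recall that $\Gamma$ is connected and regular. So to prove a match, it suffices to find the lines and conics of $Y_0$ inside $\Gamma$, and to check that one vertex has no further neighbours.

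\begin{prop}\label{P:match}
The variety $Y$ matches one of the varieties in Theorem~\ref{T:main}(2)--(5), and those in (5) arise only in type $F_4$.
\end{prop}
\begin{proof}
\emph{Case 1: $\Gamma$ contains a triangle of conics.} Then $G$ has type $C_n$ or $F_4$. We use coordinates in which the short roots are $\pm\eps_i\pm\eps_j$. The long roots are $\pm2\eps_i$ and, in type $F_4$, the vectors $(\pm1,\pm1,\pm1,\pm1)$, which we denote by their signs. Let the triangle be $2\eps_1,2\eps_2,2\eps_3$, and write $[ij]$ for the conic from $2\eps_i$ to $2\eps_j$. For $[12]$, the roots $\mu+\nu$ have the form $(+,+,\cdot,\cdot)$, and the roots $\nu+\delta$ have the form $(+,-,\cdot,\cdot)$. Every neighbour of $2\eps_1$ outside the triangle must be allowed by rule (c) for both $[12]$ and $[13]$.

\emph{Subcase 1a: a side of some such triangle has neighbours of type Q.} We may take these to be $(+,+,+,-)$ and $(+,+,-,+)$, for the side $[12]$. The first also has type Q for $[13]$, so it is joined by a conic to $(+,-,+,+)$. It now lies on two conics, so $(+,+,-,+)$ and $(+,-,+,+)$ form a conic. For this conic $2\eps_1$ has type Q, and hence $2\eps_1$ and $2\eps_4$ form a conic.

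All four $B$-spaces and $C$-spaces of $[12]$ are now occupied, and $2\eps_1$ has degree six. Applying the same argument at each $2\eps_i$, we find two tetrahedra of conics, on the vertices $2\eps_i$ and on the sign vectors with a single minus sign. Each $2\eps_i$ is joined by lines to the three sign vectors that are positive in position $i$. Thus $Y$ matches $\LG(3,6)$.

\emph{Subcase 1b: no side has a neighbour of type Q, but some side has a neighbour $\eta$ of type A.} We may take the side to be $[12]$, and then $\eta=(+,-,-,+)$ after changing the sign of $\eps_4$. The conic at $\eta$ has midpoint $\eps_4-\eps_3$. If $\eta$ had type L for $[13]$, then its partner $\eps_4-\eps_2$ would have type L for $[32]$, and $\eps_4-\eps_3$ would be a vertex. So $\eta$ has type A for $[13]$ too. This gives a second triangle of conics, whose midpoints are the $\eps_4-\eps_i$.

The other possible neighbours of $2\eps_1$ are
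\[ \pm2\eps_4,\quad \eps_1\pm\eps_4,\quad \pm\eps_4-\eps_2,\quad \pm\eps_4-\eps_3,\quad (+,-,-,-). \]
Those with negative last coordinate are excluded, because their negatives are positive combinations of vertices. The roots $\eps_4-\eps_2$ and $\eps_4-\eps_3$ are midpoints. The roots $2\eps_4$ and $\eps_1+\eps_4$ lie between $2\eps_1$ and the midpoint $\eps_4-\eps_1$, so Lemma~\ref{L:graph}(c) excludes them. Thus $Y$ matches $\PP^1\times R(2,0)$.

\emph{Subcase 1c: all neighbours of all sides have type V or L.} After relabelling, let $2\eps_1,\dots,2\eps_{a+1}$ be the vertex $2\eps_1$ together with the vertices joined to it by conics. Any two of these form a conic. Write the other neighbours of $2\eps_1$ as $\eps_1+\kappa$, with $\kappa\in K$. Taking partners gives vertices $\eps_i+\kappa$ for all $i\le a+1$. These are joined by lines to each other for fixed $\kappa$, and also for fixed $i$ by Lemma~\ref{L:LL}. Thus $Y$ matches $R(a,|K|)$.

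We record some information about $K$ for later use. In type $C_n$, rule (c) gives $K\subseteq\{\pm\eps_k:k>a+1\}$. In type $F_4$, each $\kappa$ is $\pm\eps_4$ or $\pm\eps_4-\eps_i-\eps_j$ with $i<j\le3$. Apply the last sentence of rule (c) to the three sides of the triangle. It shows that $K$ is empty if $a=3$, that the two forms of $\kappa$ do not occur together, and that two elements of the second form have opposite last coordinates. So in type $F_4$ the weights $\eta-2\eps_1$, $\eta\in\tau_{2\eps_1}\setminus2\eps_1$, are linearly independent.

\smallskip
In the remaining cases there is no triangle of conics, so each vertex lies on at most one conic. In types $B_n$ and $F_4$ we now use coordinates in which the long roots are $\pm e_i\pm e_j$. The short roots are $\pm e_i$ and, in type $F_4$, the \emph{half vectors} $\frac12(\pm1,\pm1,\pm1,\pm1)$, which we denote by their signs in angle brackets. We take $\mu=e_1$ and $\delta=e_2$. The possible neighbours of $\beta$ in $C$-spaces are then the half vectors $\hv{\pm,+,\pm,\pm}$.

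\emph{Case 2: some conic has neighbours of type Q.} Let $\beta$, $\gamma$ and these neighbours be $e_1\pm e_j$ for $j\in J$, where $2,3\in J$. Rule (a) shows that they are pairwise adjacent.

Suppose $\nu+e_2$ is a neighbour of $\beta$ of type A or L. It is not adjacent to $e_1\pm e_j$ for $j\in J\setminus2$, since it would then have type V. By rule (a), the roots $\nu\pm e_j$ are vertices adjacent to $\nu+e_2$ and to $e_1\pm e_j$, with matching signs. So they form a conic. Exchanging the roles of $2$ and $j$ shows that $\nu+e_2$ has type A. The same argument at $\gamma$ shows that no $\nu$ is a neighbour of $\beta$. Let $K$ be the set of $\nu$ for which $\nu+e_2$ is a neighbour of $\beta$. If $\beta$ has no neighbour that is a half vector, then Lemma~\ref{L:LL} shows that $Y$ matches $\PP^{|K|}\times Q^{2|J|-1}$.

Otherwise $G$ has type $F_4$. Let $\Sigma$ be the set of half vectors adjacent to some $e_1\pm e_j$, and let $\eta=\hv{s,+,a,b}\in\Sigma$ be adjacent to $\beta$. Since $\eta+ae_3-e_2$ is not a root, $\eta$ is adjacent to $e_1+ae_3$. Repeating this and taking partners, we see that $\Sigma$ is stable under sign changes in the positions $j\in J$. Moreover, $\eta$ is adjacent to the $|J|$ vertices $e_1\pm e_j$ with which it has the same sign, and to its $|J|$ partners. By rule (c) it is not adjacent to $e_1-ae_3$, so by rule (a) it is adjacent to $\hv{s,-,-a,b}$. Thus $\eta$ is also adjacent to the half vectors obtained from it by changing two signs in $J$.

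If $|J|=3$, then $K=\emptyset$. Rule (c) forces $s=+$, and $\beta$ has degree nine. We have found nine neighbours for each element of $\Sigma$, and $Y$ matches $\mathbb S_{10}\cap H$, with its decomposition $7+8$ under $\mathrm{Spin}_7$.

If $|J|=2$, then rule (c) leaves two possibilities. Either $\Sigma$ consists of the four vectors $\hv{s,\pm,\pm,b}$, or it consists of the eight vectors $\hv{+,\pm,\pm,\pm}$. The degree of $\beta$ is $5+|K|$ or $7+|K|$ respectively. Suppose $\nu\in K$. If $\eta$ were not adjacent to $\nu+e_2$, then $\eta+\nu-e_1$ would be a root in $\Psi$. This forces $s=+$ and $\nu=-be_4$, and then the negative of this root lies in $\Sigma$, which is impossible. So $\eta$ is adjacent to $\nu+e_2$, and likewise to $\nu+ae_3$.

The degree of $\eta$ is therefore at least $5+2|K|$ in the first case. In the second case, Lemma~\ref{L:LL} gives three further neighbours, so it is at least $8+2|K|$. By regularity we are in the first case, and $K=\emptyset$. Thus $Y$ matches $\Gr(2,5)\cap H$, with its decomposition $5+4$ under $\mathrm{Sp}_4$.

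\smallskip
\emph{Case 3: all neighbours of all conics have type A or L.} Suppose the neighbours of $\beta$ other than $\gamma$ are pairwise adjacent, and likewise for their partners. Then $Y$ matches $S(2^p,1^q)$, where $\beta$ has $p-1$ neighbours of type A and $q$ of type L. This scroll belongs to family (2), (3) or (4).

Otherwise, by Lemma~\ref{L:LL} and rule (a), $G$ has type $F_4$. After relabelling we may assume that $\eta=e_3+e_2$, of type A, is not adjacent to $\eta'=\hv{+,+,-,+}$. The only conic at $\eta$ has midpoint $e_3$, so $\sigma=\hv{-,+,+,+}$ is a vertex. Taking partners gives the vertices
\begin{equation}\label{E:eight}
e_1\pm e_2,\quad e_3\pm e_2,\quad \hv{+,\pm,-,+},\quad \hv{-,\pm,+,+}.
\end{equation}
Hence $\Psi$ also contains $e_4$, $e_4\pm e_2$ and $\hv{+,\pm,+,+}$. The other possible neighbours of $\beta$ are
\[ \pm e_4,\quad e_2\pm e_4,\quad \hv{\pm,+,+,+},\quad \hv{\pm,+,-,-},\quad \eta''=\hv{+,+,+,-}. \]
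The roots $-e_4$, $e_2-e_4$ and $\hv{\pm,+,-,-}$ have their negatives in $\Psi$. The vertex $\sigma$ is not adjacent to $\beta$. The root $\hv{+,+,+,+}=\eta'+e_3$ is excluded by Lemma~\ref{L:graph}(c), since $e_3$ is a midpoint. By the same lemma, if $e_4$ is a vertex then it lies in a piece of rank two with both of $e_4\pm e_2$. No piece in Proposition~\ref{P:three} contains both this piece and a conic. So $e_4$ is neither a neighbour nor a partner.

There remain only $\eta''$ and $e_4+e_2$, the latter necessarily of type A. Both lie in the span of $\beta$, $\eta$ and $\eta'$, which has type $B_3$ with short roots $\pm\eta',\pm\eta'',\pm\sigma$. Let $F$ be the piece in this span that contains the square $\beta,\eta,\sigma,\eta'$. It is not the prism of row 9, because $\eta'-\eta''=e_4-e_3$ is not a neighbour of $\beta$. So its graph is either this square or the octahedron of row 10.

Each long vertex of $F$ lies on a conic in the direction $e_2$, and each short vertex is adjacent to a long one. Hence every vertex of $F$ has a partner. Adjacent vertices have adjacent partners, by rule (c) if one of them is long and by rule (b) otherwise. Thus $Y$ matches $\PP^1\times S(2,1)$ or $\QQ$.
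\end{proof}

\subsection{Determination of the variety}

\begin{prop}\label{P:iso}
The variety $Y$, in its linear span, is projectively equivalent to the variety $Y_0$ that it matches in Proposition~\ref{P:match}.
\end{prop}
\begin{proof}
By localization, $Y$ and $Y_0$ have the same Betti numbers and Hilbert polynomial, and their canonical classes have the same degree on the curve of each edge. These curves generate the cone of effective curves of $Y$, by Proposition~\ref{P:blow}. The span of $Y$ contains $p_\rho$ for every $\rho\in\Theta$, and in each case $|\Theta|=h^0(\OO_{Y_0}(1))$.

Suppose $Y_0=S(2^p,1^q)$. The case of a conic is clear. Otherwise $Y$ has dimension $p+q\ge2$ and degree $2p+q\ge3$, and its span has dimension at least $3p+2q-1$. So $Y$ is a smooth variety of minimal degree. Its Euler characteristic is even, so it is a rational normal scroll \cite{EH87}. The directrices can be chosen $T$-stable, so they have degree at most two by Proposition~\ref{P:blow}. Hence $Y\cong Y_0$.

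In all other cases $\OO(1)-K_Y$ is positive on each edge, and so it is ample. Kodaira vanishing gives $h^0(\OO_Y(1))=|\Theta|$. Thus $Y$ is linearly normal, and $z_\rho$ is nonzero on $Y$ exactly when $\rho\in\Theta$.

If $Y_0$ is $\Gr(2,5)\cap H$, $\LG(3,6)$ or $\mathbb S_{10}\cap H$, then $Y$ is a Fano manifold of Picard number one. Its dimension, index and degree are $(5,4,5)$, $(6,4,16)$ and $(9,7,12)$ respectively. These invariants characterize $Y_0$, by the classification of del Pezzo manifolds \cite{Fu90} and of Fano manifolds of coindex three \cite{Mu89}.

For the remaining cases, take a long vertex $\beta$. The weights $\eta-\beta$ with $\eta\in\tau_\beta\setminus\beta$ pair negatively with $\beta^\vee$. So each $u_\rho$ with $\rho\in\Theta$ is a nonzero polynomial $g_\rho$ of weight $\rho-\beta$ in the $u_\eta$, and $Y$ is the closure of the graph of these polynomials. If there is only one monomial of each weight $\rho-\beta$, then this determines $Y$ up to scaling the coordinates. That is so when the weights $\eta-\beta$ are independent, which covers $\PP^1\times R(2,0)$, $\PP^1\times S(2,1)$, and $R(a,q)$ in type $F_4$. It is also so for $R(a,q)$ in type $C_n$, by the description of $K$ in Subcase 1c.

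For $\PP^{|K|}\times Q^{2|J|-1}$, take $\beta=e_1+e_2$. The polynomial $g_\gamma$ is a combination of $u_\mu^2$ and the products $u_{e_1+e_j}u_{e_1-e_j}$. All its coefficients are nonzero, by row 12 of Proposition~\ref{P:three}. Every other $g_\rho$ is a monomial, except possibly for $\rho=\nu-e_2$. For this $\rho$, use the chart at $e_1+e_3$, where there is only one monomial of the required weight. It gives a relation $z_{\nu-e_2}z_{e_1+e_3}=c\,z_{\nu+e_3}z_\gamma$ on $Y$. So $g_{\nu-e_2}$ is a multiple of $u_{\nu+e_2}g_\gamma$, and $Y$ is determined up to scaling.

For $\QQ$, again take $\beta=e_1+e_2$. The polynomial $g_\sigma$ is a combination of $u_{e_3+e_2}u_{\eta'}$ and $u_{e_4+e_2}u_{\eta''}$, with nonzero coefficients by row 10. Every other $g_\rho$ is a monomial, except for $\rho=\sigma-e_2$. The chart at $e_3+e_2$ gives $z_{\sigma-e_2}z_{e_3+e_2}=c\,z_\sigma z_{e_3}$. So $g_{\sigma-e_2}$ is a multiple of $u_\mu g_\sigma$, and $Y$ is again determined.
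\end{proof}

\section{Existence of the generic singularities}\label{S:exist}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Outside type $G_2$, the classification follows from Propositions~\ref{P:lines}, \ref{P:match}, \ref{P:iso} and \ref{P:rigid}.

In type $G_2$, let $s$ and $t$ be the reflections in the short and long simple roots. By \cite[Proposition 6.1]{Ku96}, the generic singularities are the slices of
\[ (s,sts),\quad(st,stst),\quad(ts,tsts),\quad(sts,ststs),\quad(t,tstst). \]
The last comes from a tangent hyperplane section of $Q^5$, so it is the cone over $Q^3$. The others are singular normal toric surfaces. Their two vertices span a sublattice of index $3$, $2$, $2$ and $3$ in the root lattice, so in each case the lattice of the surface is the root lattice. We get the cone over a twisted cubic, the cone over a conic twice, and $z_1z_2=z_3^3$.

It remains to realize the varieties in families (1)--(5).

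\emph{Varieties of lines.} The union of the lines through the base point of a generalized Grassmannian $G/P$ is irreducible and $P$-stable. So it is a Schubert variety, and it is the cone over the variety of lines (see also \cite{KR17}). The varieties of lines are smooth and are listed in \cite{LM03}. Simply-laced groups give family (1), odd orthogonal Grassmannians give family (2), and Lagrangian Grassmannians give $R(a,0)$. The four Grassmannians of type $F_4$ give $\LG(3,6)$, $\PP^1\times R(2,0)$, $\mathbb S_{10}\cap H$, and a non-trivial $Q^4$-bundle over $\PP^1$. By the classification, the last is $\QQ$.

\emph{Toric examples.} Suppose that $\ell(w)-\ell(x)$ is the rank of $G$. Suppose also that $E_0$ is a set of vertices of $N(x,w)$ which generates the root lattice, and whose cone contains $\Psi_x$. Then $T$ has a dense orbit in $N(x,w)$, so $N(x,w)$ is the normal toric variety of this cone. We apply this three times.

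In type $B_n$, with $n=p+q+1$ and $p,q\ge1$, take
\[ x=[n,\dots,p+2,\ p,\dots,1,\ \overline{p+1}],\qquad w=[\overline{p+1},\ n,\dots,p+2,\ p,\dots,2,\ \bar1]. \]
Counting inversions gives $\ell(w)-\ell(x)=n$. Let $E_0$ consist of the roots $\eps_i\pm\eps_{p+1}$ for $i\le p$, together with $\eps_j$ and $\eps_j+\eps_{p+1}$ for $j\ge p+2$. These are vertices, by the tableau criterion for Bruhat order. The other roots of $\Psi_x$ are the $\eps_i$ with $i\le p$ and the $\eps_i+\eps_j$ with $i,j\ne p+1$. We obtain the cone over $S(2^p,1^q)$.

In type $C_n$, with $m=a+1$, $n=m+q$ and $q\ge1$, take
\[ x=[\overline{m+1},\dots,\bar n,\ m,\dots,1],\qquad w=[\bar1,\ \overline{m+1},\dots,\bar n,\ m,\dots,2]. \]
Again $\ell(w)-\ell(x)=n$. Let $E_0$ consist of the roots $2\eps_i$ and $\eps_i-\eps_k$ for $i\le m<k$. These are vertices, and the other roots of $\Psi_x$ are the $\eps_i+\eps_j$ with $i<j\le m$. We obtain the cone over $R(a,q)$.

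In type $F_4$, take the simple roots $\alpha_1=e_3-e_4$, $\alpha_2=e_1-e_3$, $\alpha_3=\hv{-,-,+,+}$ and $\alpha_4=e_2$. The element $u=s_1s_2s_3s_4$ sends $\alpha_1$ to $\alpha_2$ and $\alpha_3$ to $\alpha_4$. Let $x=us_1s_3$, which has length $6$. The word $s_3us_2$ is reduced. Let $w$ be the longest element of $W_{\{2,4\}}s_3us_2W_{\{1,3\}}$, so that $\ell(w)\le10$.

Let $E_0$ be the set \eqref{E:eight}. It is the union of the $W_{\{2,4\}}$-orbits of $\alpha_3$ and of $u\alpha_2=e_3-e_2$. For $\rho\in E_0$, the element $s_\rho x$ lies in the double coset of $s_3u$ or of $us_2$, so $s_\rho x\le w$. Since $E_0$ spans a space of dimension four, $\ell(w)-\ell(x)=4$. The other roots of $\Psi_x$ are $e_1$, $e_3$, $e_4$, $e_4\pm e_2$, $e_1+e_3$, $e_1+e_4$, $e_3+e_4$ and $\hv{+,\pm,+,+}$, all of which lie in the cone of $E_0$. We obtain the cone over $\PP^1\times S(2,1)$.

\emph{The variety $\Gr(2,5)\cap H$.} We use a multicone, as in \cite{BrP99}. In type $F_4$, let $P$ be the parabolic subgroup whose Levi subgroup $L$ has simple roots $\alpha_2$ and $\alpha_3$. The Schubert variety $X=\overline{Ps_1s_4P}/P$ has dimension at most $2+4$. The root vectors $f_1$ and $f_4$ of $-\alpha_1$ and $-\alpha_4$ commute. They are highest weight vectors for $L$, and they generate the representations $\Lambda^2_0\C^4$ and $\C^4$ of $\mathrm{Sp}_4$. The closure of $L\cdot(\C f_1+\C f_4)$ is
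\[ \{(\omega,v)\in\Lambda_0^2\C^4\oplus\C^4:\ \omega\wedge\omega=0,\ v\wedge\omega=0\}, \]
which is the six-dimensional cone over $\Gr(2,5)\cap H$. The exponential map embeds it as a closed subvariety of the intersection of $X$ with the open cell around the base point. By dimension, it is the whole intersection.
\end{proof}

\begin{rmk}
Theorem~\ref{T:tvar} does not extend to type $F_4$ with the list of Theorem~\ref{T:main}. In the coordinates of Case 1, consider the fifteen roots $\eps_i+\eps_j$, $\eps_i+\eps_j+(-,-,-,+)$ and $\eps_i+\eps_4$, where $i,j\le3$. They lie in a half-space, and they are the weights of the scroll of $\OO(2)^2\oplus\OO(1)$ on $\PP^2$. The cone over this scroll is $T$-stable and has an isolated singularity, but it is not on the list.
\end{rmk}

Two problems are left open. Theorem~\ref{T:main} classifies the singularities, but it does not list all the pairs $(x,w)$ at which each one occurs. It also does not cover affine flag varieties. There, minimal nilpotent orbit closures and further Kleinian singularities appear \cite{MOV05}, and a single blow-up is no longer enough.

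\begin{thebibliography}{MOV05}
\bibitem[BB03]{BB03} S. Billey and T. Braden, \emph{Lower bounds for Kazhdan--Lusztig polynomials from patterns}, Transform. Groups 8 (2003).
\bibitem[Bi98]{Bi98} S. Billey, \emph{Pattern avoidance and rational smoothness of Schubert varieties}, Adv. Math. 139 (1998).
\bibitem[BL00]{BL00} S. Billey and V. Lakshmibai, \emph{Singular loci of Schubert varieties}, Birkh\"auser, 2000.
\bibitem[BP05]{BP05} S. Billey and A. Postnikov, \emph{Smoothness of Schubert varieties via patterns in root subsystems}, Adv. in Appl. Math. 34 (2005).
\bibitem[Br99]{Br99} M. Brion, \emph{Rational smoothness and fixed points of torus actions}, Transform. Groups 4 (1999).
\bibitem[BrP99]{BrP99} M. Brion and P. Polo, \emph{Generic singularities of certain Schubert varieties}, Math. Z. 231 (1999).
\bibitem[BW03]{BW03} S. Billey and G. Warrington, \emph{Maximal singular loci of Schubert varieties in $SL(n)/B$}, Trans. Amer. Math. Soc. 355 (2003).
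\bibitem[Ca94]{Ca94} J. Carrell, \emph{The Bruhat graph of a Coxeter group, a conjecture of Deodhar, and rational smoothness of Schubert varieties}, Proc. Sympos. Pure Math. 56 (1994).
\bibitem[CK03]{CK03} J. Carrell and J. Kuttler, \emph{Smooth points of $T$-stable varieties in $G/B$ and the Peterson map}, Invent. Math. 151 (2003).
\bibitem[CK06]{CK06} J. Carrell and J. Kuttler, \emph{Singularities of Schubert varieties, tangent cones and Bruhat graphs}, Amer. J. Math. 128 (2006).
\bibitem[Co03]{Co03} A. Cortez, \emph{Singularit\'es g\'en\'eriques et quasi-r\'esolutions des vari\'et\'es de Schubert pour le groupe lin\'eaire}, Adv. Math. 178 (2003).
\bibitem[EH87]{EH87} D. Eisenbud and J. Harris, \emph{On varieties of minimal degree (a centennial account)}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem[Fu90]{Fu90} T. Fujita, \emph{Classification theories of polarized varieties}, Cambridge University Press, 1990.
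\bibitem[GG26]{GG26} C. Gaetz and Y. Gao, \emph{Reflection subgroups and the Lookup Conjecture}, arXiv:2611.33572.
\bibitem[HM97]{HM97} J.-M. Hwang and N. Mok, \emph{Uniruled projective manifolds with irreducible reductive $G$-structures}, J. Reine Angew. Math. 490 (1997).
\bibitem[H\"o07]{Ho07} A. H\"oring, \emph{Uniruled varieties with split tangent bundle}, Math. Z. 256 (2007).
\bibitem[KLR03]{KLR03} C. Kassel, A. Lascoux and C. Reutenauer, \emph{The singular locus of a Schubert variety}, J. Algebra 269 (2003).
\bibitem[KMS04]{KMS04} J. Koolen, V. Moulton and D. Stevanovi\'c, \emph{The structure of spherical graphs}, European J. Combin. 25 (2004).
\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[KR17]{KR17} M. Kerr and C. Robles, \emph{Variations of Hodge structure and orbits in flag varieties}, arXiv:1407.4507.
\bibitem[Ku96]{Ku96} S. Kumar, \emph{The nil Hecke ring and singularity of Schubert varieties}, Invent. Math. 123 (1996).
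\bibitem[LM03]{LM03} J. M. Landsberg and L. Manivel, \emph{On the projective geometry of rational homogeneous varieties}, Comment. Math. Helv. 78 (2003).
\bibitem[Ma01a]{Ma01a} L. Manivel, \emph{Le lieu singulier des vari\'et\'es de Schubert}, Int. Math. Res. Not. (2001).
\bibitem[Ma01b]{Ma01b} L. Manivel, \emph{Generic singularities of Schubert varieties}, arXiv:math/0105239.
\bibitem[MOV05]{MOV05} A. Malkin, V. Ostrik and M. Vybornov, \emph{The minimal degeneration singularities in the affine Grassmannians}, Duke Math. J. 126 (2005).
\bibitem[Mu89]{Mu89} S. Mukai, \emph{Biregular classification of Fano 3-folds and Fano manifolds of coindex 3}, Proc. Natl. Acad. Sci. USA 86 (1989).
\bibitem[RS16]{RS16} E. Richmond and W. Slofstra, \emph{Billey--Postnikov decompositions and the fibre bundle structure of Schubert varieties}, Math. Ann. 366 (2016).
\bibitem[Sc73]{Sc73} M. Schlessinger, \emph{On rigid singularities}, Rice Univ. Studies 59 (1973).
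\end{thebibliography}

\end{document}
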